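\documentclass[a4paper,11pt,leqno]{article}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{(1)}
\setlist{nosep}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\cHom}{\mathcal{H}\mathit{om}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
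\newcommand{\G}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator*{\colim}{colim}
\numberwithin{equation}{section}

\begin{document}
\title{Nearby cycles of motives over general bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop nearby cycles over bases of arbitrary dimension in stable motivic
homotopy theory, in any characteristic, inverting only the residue
characteristics. The nearby cycles of a constructible motive form a module
over the nearby cycles of the unit. We prove that, after a blow-up of the
base, this module is compact and its formation commutes with base change,
external products and duality. These are the motivic forms of theorems of
Orgogozo, Illusie and Lu--Zheng. They follow from a global theorem: after an
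alteration of the base, the direct image $j_*M$ from a dense open subset
commutes with every base change as a module over $j_*\one$. We deduce a
valuative criterion for the universal local acyclicity of rational motives.
\end{abstract}

\tableofcontents

\section*{Introduction}
\subsection{Over a valuation ring}

Let $P$ be a set of prime numbers and let $A=\Z[1/\ell,\ \ell\notin P]$. All
schemes are quasi-compact separated $A$-schemes, so their nonzero residue
characteristics lie in $P$. Let $E$ be a commutative algebra in the stable
motivic homotopy $\infty$-category $\SH(A)[P^{-1}]$. For a scheme $X$, let
$D(X)$ be the $\infty$-category of modules in $\SH(X)$ over the pullback of
$E$. We call its objects \emph{motives}, and write $D_c(X)$ for the
subcategory of compact, or \emph{constructible}, objects. The main case is
$D=\SH[P^{-1}]$, which for empty $P$ is $\SH$ in characteristic zero, with
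integral coefficients. Other choices of $E$ give modules over motivic
cohomology, homotopy $K$-theory or algebraic cobordism with $P$ inverted, and
Beilinson motives over $\Z$.

By a \emph{geometric local ring} we mean an integrally closed local domain
$R$ whose fraction field $K$ is algebraically closed. Let $k$ be its residue
field. For $f\colon X\to\Spec(R)$, consider
$X_K\xrightarrow{j}X\xleftarrow{i}X_k$ and put
\[
\Psi_R=i^*j_*\colon D(X_K)\to D(X_k),\qquad \chi_R=\Psi_R(\one_K)\in D(k).
\]
Then $\chi_R$ is a commutative algebra and $\Psi_RM$ is a module over its
pullback to $X_k$. The basic example of $R$ is the integral closure of a
strict localization $S_{(s)}$ in an algebraic geometric point $t$ of
$S_{(s)}$. For \'etale sheaves, $\Psi_R$ is then the shredded nearby cycle
functor \cite[Section 4.1]{LZ}, whose stalks are the cohomology of the Milnor
fibers.

For torsion \'etale sheaves, $\chi_R$ is the constant sheaf. For motives it
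is not. For instance, with rational motives and $R$ the integral closure of
$\mathbb{C}[[t]]$ in the field of Puiseux series, we have
$\chi_R\simeq\one\oplus\one(-1)[-1]$, whereas $\chi_{\mathbb{C}}=\one$. So
$\Psi_R$ fails to commute with base change even for the unit, and the
statements have to be made relative to $\chi_R$.

\begin{definition}\label{d.good}
Let $f\colon X\to\Spec(R)$ be of finite presentation. We say that $M\in
D_c(X_K)$ is \emph{good} over $R$ if the following hold for the canonical
maps.
\begin{enumerate}
\item (Constructibility) $\Psi_RM$ is a compact $\chi_R$-module.
\item (Base change) For every injective local homomorphism $R\to R'$ of
geometric local rings, with $k'$ the residue field of $R'$, we have
\[(\Psi_RM)|_{X_{k'}}\otimes_{\chi_R}\chi_{R'}\simto\Psi_{R'}M.\]
\item (K\"unneth formula) For every $R$-scheme $Y$ and every $N\in D(Y_K)$,
we have
\[\Psi_RM\boxtimes_{\chi_R}\Psi_RN\simto\Psi_R(M\boxtimes N).\]
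\item (Duality) For every $N\in D(K)$, we have
\[\Psi_R\cHom(M,f_K^!N)\simto\cHom_{\chi_R}(\Psi_RM,f_k^!\Psi_RN).\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{t.V}
Let $V$ be a valuation ring, of any rank, with algebraically closed fraction
field $K$. Let $X$ be a $V$-scheme of finite presentation. Then every $M\in
D_c(X_K)$ is good over $V$.
\end{theorem}

Motivic nearby cycles over a base of dimension one are due to Ayoub, who
proved constructibility, the K\"unneth formula and duality in characteristic
zero \cite{Ayo07} and for \'etale motives \cite{Ayo14}. See \cite{JY2},
\cite{Park} and \cite{Preis} for further work. The use of modules over
$i^*j_*\one$ goes back to Spitzweck \cite{Spi}. It is central to the
description of rigid analytic motives by Ayoub, Gallauer and Vezzani
\cite{AGV} (see also \cite{BGV}). For \'etale sheaves, Theorem \ref{t.V}
corresponds to results of Hansen and Scholze \cite[Section 4]{HS}.

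\subsection{Over general bases}

Over a base of dimension at least two, the nearby cycles of a constructible
\'etale sheaf need not be constructible or compatible with base change.
Orgogozo proved that both defects disappear after a modification of the base
\cite{Org}. The K\"unneth formula in this setting is due to Illusie
\cite{Ill}, and duality is due to Lu and Zheng \cite[Theorem 0.3]{LZ}. Ito
made the modification independent of $n$ for the sheaves $\Z/n\Z$ \cite{Ito}.
Our main result establishes all four properties for motives.

\begin{theorem}\label{t.mod}
Let $X\to S$ be a morphism of finite type of Noetherian schemes and let $M\in
D_c(X)$. There exists a blow-up $S'\to S$ with nowhere dense center such
that, for every geometric local ring $R$ and every morphism $\Spec(R)\to S'$,
the motive $M|_{X_K}$ is good over $R$.
\end{theorem}

The base need not be excellent or finite-dimensional. We deduce Theorem
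\ref{t.mod} from the following global statement, which involves neither local
rings nor geometric points. It shows that one module on $X_{S'}$ determines
the nearby cycles along all specializations starting in $U$.

\begin{theorem}\label{t.alt}
Let $f\colon X\to S$ be a morphism of finite type of Noetherian schemes, with
$S$ integral, and let $M\in D_c(X)$. There exist an alteration $S'\to S$ and
a dense open immersion $j\colon U\to S'$ with the following properties, where
$\cA=j_*\one_U$, $M_U=M|_{X_U}$ and $M_U^\vee=\cHom(M_U,f_U^!\one_U)$.
\begin{enumerate}
\item $j_*M_U$ is a compact $\cA$-module on $X_{S'}$.
\item For every morphism $g\colon W\to T$ of $S'$-schemes with $W$ lying over
$U$, and every $N\in D(W)$, we have
\[j_*M_U\boxtimes_{\cA}g_*N\simto g_*(M_U\boxtimes N).\]
\item For every $S'$-scheme $T$ and every $\cA$-module $G$ on $T$, we have
\[j_*(M_U^\vee)\boxtimes_{\cA}G\simto\cHom_{\cA}((j_*M_U)|_{X_T},f_T^!G).\]
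\end{enumerate}
\end{theorem}

For $X=S$, part (3) shows that $j_*M_U$ is a dualizable $j_*\one$-module.
This may be viewed as a motivic local monodromy theorem in several variables.

Our last result concerns local acyclicity. Condition (1) below is the
formulation of universal strong local acyclicity that makes sense for motives
(cf.\ \cite{JY}).

\begin{theorem}\label{t.ULA}
Assume that $P$ is the set of all primes and that $E$ is orientable, as is
the case for Beilinson motives. Let $X\to S$ be a morphism of finite type of
Noetherian schemes and let $M\in D_c(X)$. The following are equivalent.
\begin{enumerate}
\item For every morphism $g\colon W\to T$ of $S$-schemes and every $N\in
D(W)$, the map $M\boxtimes g_*N\to g_*(M\boxtimes N)$ is an isomorphism.
\item For every valuation ring $V$ over $S$ with algebraically closed
fraction field, the map $M|_{X_k}\otimes\chi_V\to\Psi_V(M|_{X_K})$ is an
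isomorphism.
\end{enumerate}
\end{theorem}

Preis proved a criterion of this kind over excellent traits, in terms of
Ayoub's functor \cite[Theorem B]{Preis}. For \'etale sheaves over general
bases, see \cite[Section 3]{HS}.

Orgogozo, and Lu and Zheng, argue with truncations and cohomological descent.
In $\SH$ neither the standard $t$-structure on \'etale sheaves nor descent
along alterations is available. Instead we introduce the class of
\emph{admissible} motives, generated from the unit by four rules (Definition
\ref{d.adm}). Admissible motives have all the required properties for formal
reasons, and each rule involves only finitely many data, so that
admissibility spreads out. The key point is that over $V$ \emph{every}
constructible motive is admissible (Theorem \ref{t.adm}). Its proof combines
an induction on monomial morphisms with Temkin's refinement \cite{Tem} of the
log smooth alteration theorem of Gabber and Illusie--Temkin \cite[X]{ILO}.
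The fourth rule abstracts Deligne's global-to-local argument \cite{Del}. The
strategy of treating valuation rings first is taken from \cite{HS}.

We leave two questions open. We do not know whether the inversion of $P$ can
be avoided. We also do not obtain the motivic form of Gabber's theorem that
local acyclicity is universal \cite[Corollary 6.6]{LZ}; see Remark
\ref{r.Gabber}.

\paragraph*{Organization}
Section \ref{s.1} introduces admissible motives and proves the K\"unneth
formula and duality for them. Section \ref{s.2} contains the geometric part
of the argument and the proof of Theorem \ref{t.V}. Theorems \ref{t.alt} and
\ref{t.mod} are proved in Section \ref{s.3}, and Theorem \ref{t.ULA} in
Section \ref{s.4}.

\section{Admissible motives}\label{s.1}

This section is formal. Its purpose is to reduce the properties in
Definition \ref{d.good} and Theorem \ref{t.alt} to a single condition that is
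stable under base change and spreads out.

\subsection{Conventions}

We use the following facts from \cite{Ayo07} and \cite{CD}, extended to
non-Noetherian schemes in \cite[Appendix C]{Hoy}. A morphism and its base
changes are often denoted by the same letter, and smooth morphisms are of
finite presentation.
\begin{enumerate}[(F1)]
\item $D$ has the six operations. For $h$ of finite presentation, $h_!$
commutes with all pullbacks and satisfies the projection formula, and $h^!$
commutes with all direct images. For $h$ proper, $h_!=h_*$. For $h$ smooth,
$h^*$ commutes with all direct images, and $h^!$ is $h^*$ tensored with an
invertible object. Zariski descent holds, and so does localization for closed
immersions of finite presentation.
\item $D(X)$ is compactly generated, and $D_c(X)$ is the thick subcategory
generated by the objects $h_!\one(n)$, with $h$ smooth and $n\in\Z$. It is
preserved by pullbacks, and by $h_!$ for $h$ of finite presentation.
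\item (Continuity) Let $X=\lim X_\alpha$ be a cofiltered limit with affine
transition morphisms. Then $D_c(X)\simeq\colim D_c(X_\alpha)$. For $C\in
D_c(X_\alpha)$ and $G\in D(X_\alpha)$, we have
$\Hom(C|_X,G|_X)=\colim_\beta\Hom(C|_{X_\beta},G|_{X_\beta})$.
\end{enumerate}

Let $\cA$ be a commutative algebra in $D(S)$. By an $\cA$-module on an
$S$-scheme $X$ we mean a module over $\cA|_X$. These modules again satisfy
(F1), and $h^*$, $h_*$, $h_!$, $h^!$ commute with the forgetful functors
(cf.\ \cite[Section 7.2]{CD}). The compact $\cA$-modules form the thick
subcategory generated by the modules $\cA\otimes C$ with $C\in D_c(X)$. Hence
they are preserved by pullbacks and by $h_!$. By Mayer--Vietoris, compactness
can be checked on a finite open cover. For $\cA$-modules $F$ on $X$ and $G$
on $T$, we put $F\boxtimes_\cA G=F|_{X_T}\otimes_\cA G|_{X_T}$, where
$X_T=X\times_ST$.

\subsection{Definition}

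A \emph{pair} $(S,U)$ is an arbitrary morphism of schemes $j\colon U\to S$. A
morphism of pairs is a commutative square. We write $(R,K)$ for
$(\Spec(R),\Spec(K))$.

\begin{definition}\label{d.adm}
Let $(S,U)$ be a pair. Suppose given, for each $S$-scheme $X$ of finite
presentation, a strictly full subcategory $\cC(X)\subseteq D_c(X_U)$. We say
that the family $\cC$ is \emph{closed} if it satisfies the following rules,
in which $M\in D_c(X_U)$.
\begin{enumerate}[({A}1)]
\item Each $\cC(X)$ is thick and stable under Tate twists, and
$\one_U\in\cC(S)$.
\item Let $h\colon X'\to X$ be smooth. If $M\in\cC(X)$, then
$h^*M\in\cC(X')$. The converse holds if $h$ has sections Zariski locally on
$X$.
\item Let $h\colon X\to Y$ be proper. If $M\in\cC(X)$, then $h_*M\in\cC(Y)$.
\item Let $h\colon X\to Y$ be proper. Let $\Sigma_1,\dots,\Sigma_r$ be
disjoint closed subschemes of $X$ of finite presentation, with complement
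$X^\circ$, such that each $\Sigma_a\to Y$ is a closed immersion. If
$M|_{X^\circ_U}\in\cC(X^\circ)$ and $h_*M\in\cC(Y)$, then $M\in\cC(X)$.
\end{enumerate}
We say that $M$ is \emph{admissible} on $X$, relative to $(S,U)$, if it
belongs to $\cC(X)$ for the smallest closed family $\cC$.
\end{definition}

Although $M$ lives on $X_U$, the morphisms in these rules are defined over
$S$. Admissibility therefore depends on the model $X$.

\begin{remark}\label{r.local}\leavevmode
\begin{enumerate}
\item Admissibility is Zariski local on $X$. Indeed, let $(X_a)$ be a finite
cover by quasi-compact open subsets on which $M$ is admissible. The pullback
of $M$ to $\coprod X_a$ is admissible by (A3) and (A1), and (A2) applies.
\item If $h$ is a closed immersion and $h_*M$ is admissible, then $M$ is
admissible. This is (A4) with $\Sigma_1=X$.
\item Let $S_1\subseteq S$ be a quasi-compact open subset containing the
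image of $U$. A motive that is admissible relative to $(S_1,U)$ is admissible
relative to $(S,U)$. Indeed, the motives admissible relative to $(S,U)$ form
a closed family on $S_1$-schemes, as $\one_U$ is admissible on $S_1$ by (A2).
\end{enumerate}
\end{remark}

\begin{lemma}\label{l.limit}\leavevmode
\begin{enumerate}
\item Pullback along a morphism of pairs preserves admissibility.
\item Let $(S,U)$ be the limit of a cofiltered system of pairs
$(S_\alpha,U_\alpha)$ with affine transition morphisms. Let $X$ be an
$S_\alpha$-scheme of finite presentation and let $M\in D_c(X_{U_\alpha})$. If
the pullback of $M$ to $(S,U)$ is admissible, then so is its pullback to some
$(S_\beta,U_\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The hypotheses on morphisms in (A2)--(A4) are stable under base change,
and $h_*$ commutes with pullback for $h$ proper. So the motives with
admissible pullback form a closed family.

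(2) Any $S$-scheme $Y$ of finite presentation, together with $L\in D_c(Y_U)$,
descends to some index, and two descents become isomorphic at a further
index. This follows from \cite[Section 8]{EGA} and (F3). Let $\cC(Y)$ consist
of those $L$ that have an admissible descent. By (1), every descent of such
an $L$ is eventually admissible. It thus suffices to show that $\cC$ is
closed. Morphisms and retractions of constructible motives descend by (F3),
which gives (A1). Each instance of (A2)--(A4) involves finitely many schemes
and morphisms of finite presentation. The properties required of them
(smooth, proper, closed immersion, disjoint, having sections on a finite open
cover) hold at some index by \cite[8.10.5, 17.7.8]{EGA}. We apply the rule at
an index where, in addition, the motives in its hypothesis are admissible.
\end{proof}

\subsection{K\"unneth formula and duality}

Let $j\colon U\to S$ be a pair and put $\cA=j_*\one_U$. Let $f\colon X\to S$
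be of finite presentation and let $M\in D_c(X_U)$. Since $j_*$ is lax
symmetric monoidal, $j_*M$ is an $\cA$-module on $X$ through the map
$f^*j_*\one_U\to j_*\one_{X_U}$. Put $M^\vee=\cHom(M,f^!\one_U)$.

\begin{construction}\label{c.kappa}
Let $g\colon W\to T$ be a pair over $(S,U)$ and let $N\in D(W)$. Then $g_*N$
is an $\cA$-module on $T$ through the base change map $\cA|_T\to g_*\one_W$.
The counits $j^*j_*M\to M$ and $g^*g_*N\to N$ are linear over the counit
$j^*\cA\to\one_U$. They give a map $g^*(j_*M\boxtimes_\cA g_*N)\to M\boxtimes
N$ on $X_W$, whose adjoint is
\begin{equation}\label{e.kappa}
\kappa(M,N)\colon j_*M\boxtimes_\cA g_*N\to g_*(M\boxtimes N).
\end{equation}
\end{construction}

\begin{construction}\label{c.delta}
Let $T$ be an $S$-scheme and let $G$ be an $\cA$-module on $T$. Evaluation
induces a pairing
\begin{equation}\label{e.pair}
j_*M\otimes_\cA j_*(M^\vee)\to j_*f^!\one_U\simeq f^!\cA.
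\end{equation}
We also have a map $f^!\cA\boxtimes_\cA G\to f_T^!G$, adjoint to
$f_{T!}(f^!\cA\boxtimes_\cA G)\simeq(f_!f^!\cA)|_T\otimes_\cA G\to G$.
Combining the two, we get by adjunction
\begin{equation}\label{e.delta}
\delta(M,G)\colon j_*(M^\vee)\boxtimes_\cA G\to\cHom_\cA((j_*M)|_{X_T},f_T^!G).
\end{equation}
\end{construction}

\begin{prop}\label{p.formal}
Let $M$ be admissible. Then $j_*M$ is a compact $\cA$-module, and all the
maps $\kappa(M,N)$ and $\delta(M,G)$ are isomorphisms.
\end{prop}

\begin{proof}
We show that the constructible motives satisfying the conclusion form a
closed family.

(A1) The sources and targets of $\kappa$ and $\delta$, and $j_*M$, are exact
in $M$ and compatible with twists. For $X=S$ and $M=\one_U$, we have
$j_*M=\cA$, and the two maps are the identities of $g_*N$ and of $G$.

(A2) Let $h$ be smooth. Then $h^*$ commutes with $j_*$, $g_*$ and
$\otimes_\cA$. Moreover, $(h^*M)^\vee\simeq h^!(M^\vee)$, the functor $h^!$
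commutes with $j_*$ and with $-\boxtimes_\cA G$, and
$\cHom_\cA(h^*-,h^!-)\simeq h^!\cHom_\cA(-,-)$. The pairing \eqref{e.pair}
for $h^*M$ is obtained from that for $M$ through the map $h^*(-)\otimes
h^!(-)\to h^!(-\otimes-)$. Therefore
\[
j_*h^*M\simeq h^*j_*M,\qquad \kappa(h^*M,N)\simeq h^*\kappa(M,N),\qquad
\delta(h^*M,G)\simeq h^!\delta(M,G).
\]
This gives the first half of (A2). Suppose that $h$ has local sections. Then
$h^*$ and $h^!$ are conservative after any base change. If $h^*j_*M$ is
compact, pulling back along the sections shows that $j_*M$ is locally
compact, hence compact. This gives the second half.

(A3) Let $h$ be proper. Then $h_*$ commutes with $j_*$ and $g_*$, and it
commutes with external products by proper base change and the projection
formula. Moreover, $(h_*M)^\vee\simeq h_*(M^\vee)$ and
$\cHom_\cA(h_*-,-)\simeq h_*\cHom_\cA(-,h^!-)$. The pairing \eqref{e.pair}
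for $h_*M$ is obtained from that for $M$ through the lax monoidal structure
of $h_*$ and the counit $h_*h^!\to\id$. Therefore
\begin{equation}\label{e.proper}
j_*h_*M\simeq h_*j_*M,\qquad \kappa(h_*M,N)\simeq h_*\kappa(M,N),\qquad
\delta(h_*M,G)\simeq h_*\delta(M,G).
\end{equation}

(A4) Let $u\colon X^\circ\to X$ and $i_a\colon\Sigma_a\to X$ be the
inclusions. Let $C$ be the cone of $\kappa(M,N)$ or of $\delta(M,G)$. By the
formulas for (A2), $u^*C=0$, so that $C\simeq\bigoplus_ai_{a*}C_a$ by
localization. By \eqref{e.proper}, $\bigoplus_a(hi_a)_*C_a\simeq h_*C=0$. As
$hi_a$ is a closed immersion, $(hi_a)_*$ is fully faithful. Hence $C=0$.

It remains to show that $F=j_*M$ is compact. Consider the distinguished
triangle
\[u_!u^*F\to F\to\bigoplus_ai_{a*}i_a^*F\to.\]
The first term is compact, and so is $h_*F$. Applying $h_*$, we see that
$(hi_a)_*i_a^*F$ is compact. Its pullback by $hi_a$, which is $i_a^*F$, is
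then compact. So the third term is compact, and hence so is $F$.
\end{proof}

\begin{cor}\label{c.good}
Let $R$ be a geometric local ring with fraction field $K$. If $M\in D_c(X_K)$
is admissible relative to $(R,K)$, then $M$ is good over $R$.
\end{cor}

\begin{proof}
The functor $i^*$ carries $\cA$ to $\chi_R$, preserves compact modules and
commutes with relative tensor products. This gives Definition \ref{d.good}
(1). Parts (2) and (3) are the restrictions to the closed fiber of
$\kappa(M,\one)$ for the pair $(R',K')$ and of $\kappa(M,N)$ for the pair
$(Y,Y_K)$. Here $K'$ is the fraction field of $R'$.

For (4), note that $\kappa(M,\one)$ for the pair $(K,K)$ is an isomorphism
$j^*j_*M\otimes_{j^*\cA}\one\simeq M$. By adjunction,
\[
j_*\cHom(M,f^!N)\simeq\cHom_\cA(j_*M,j_*f^!N)\simeq\cHom_\cA(j_*M,f^!j_*N).
\]
Under this identification the map in (4) is the restriction map
\[\rho\colon i^*\cHom_\cA(j_*M,f^!j_*N)\to\cHom_{\chi_R}(\Psi_RM,f_k^!\Psi_RN).\]
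By construction $\rho\circ i^*\delta(M,j_*N)=\delta(M,\Psi_RN)$. Both maps
$\delta$ are isomorphisms, so $\rho$ is one.
\end{proof}

\section{Nearby cycles over valuation rings}\label{s.2}

Throughout this section, $V$ is a valuation ring with algebraically closed
fraction field $K$, and admissibility is relative to $(V,K)$. By Corollary
\ref{c.good}, Theorem \ref{t.V} is a consequence of the following.

\begin{theorem}\label{t.adm}
Let $X$ be a $V$-scheme of finite presentation. Every object of $D_c(X_K)$ is
admissible on $X$.
\end{theorem}

\subsection{Monomial morphisms}

A morphism $o\colon\G_{m,K}^n\to\PP^N_K$ is \emph{monomial} if it has the
form
\[
x\mapsto(c_0x^{m_0}:\dots:c_Nx^{m_N}),\qquad c_a\in K^\times,\quad m_a\in\Z^n.
\]
It factors through each standard affine chart $\A^N_K$, and we also call the
resulting morphism to $\A^N_K$ monomial. We do not require $o$ to be an
immersion.

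\begin{prop}\label{p.mono}
For $o$ monomial, $o_!\one$ is admissible on $\PP^N_V$.
\end{prop}

\begin{proof}
We use induction on $n$. Suppose that $m_a=m_b$ for some $a\neq b$. Since $V$
is a valuation ring, we may assume $c_b/c_a\in V$. Then $o$ is the composite
of a monomial morphism to $\PP^{N-1}_K$ with the generic fiber of the closed
immersion $\PP^{N-1}_V\to\PP^N_V$ defined by $z_b=(c_b/c_a)z_a$. By (A3), we
may therefore assume that the $m_a$ are distinct. In particular $N=0$ if
$n=0$.

We apply (A4) to $h\colon\PP^N_V\to\Spec(V)$ and the $N+1$ coordinate
sections. The motive $h_*o_!\one$ is the direct image with compact support of
the unit of $\G_{m,K}^n$. It is a finite sum of objects $\one(a)[b]$, hence
admissible. The complement of the coordinate sections is covered by the open
subsets $Y_{ab}=\{z_az_b\neq0\}$ for $a\neq b$. By Remark \ref{r.local} (1),
it suffices to show that $o_!\one$ is admissible on each $Y_{ab}$.

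We have $Y_{ab}\simeq\G_{m,V}\times\A^{N-1}_V$, with first coordinate
$z_a/z_b$. The pullback of this coordinate by $o$ is $cx^m$, with
$m=m_a-m_b\neq0$. After a change of basis of $\Z^n$, we have $x^m=x_1^e$ with
$e\ge1$. Since $K$ is algebraically closed, we may rescale $x_1$ so that
$c=1$. Writing $x'=(x_2,\dots,x_n)$, we then have
\[
o(x_1,x')=\bigl(x_1^e,\ (x_1^{e_l}\,o'_l(x'))_{1\le l\le N-1}\bigr),
\]
where $e_l\in\Z$ and $o'=(o'_l)\colon\G_{m,K}^{n-1}\to\A^{N-1}_K$ is
monomial. Thus $o=\pi\circ(\id\times o')$, where
\[
\pi\colon\G_{m,V}\times\A^{N-1}_V\to Y_{ab},\qquad
(w,(y_l))\mapsto(w^e,(w^{e_l}y_l))
\]
is a finite morphism defined over $V$. It follows that $o_!\one\simeq
\pi_*p^*o'_!\one$ on $(Y_{ab})_K$, where $p$ is the projection to
$\A^{N-1}_V$. By the induction hypothesis and restriction to a chart,
$o'_!\one$ is admissible on $\A^{N-1}_V$. We conclude by (A2) and (A3).
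\end{proof}

\subsection{Log smooth morphisms}

\begin{prop}\label{p.log}
Let $Y$ and $S$ be regular Noetherian schemes with strict normal crossing
divisors $\Gamma$ and $\Delta$, and let $(Y,\Gamma)\to(S,\Delta)$ be a log
smooth morphism of finite type. Let $\Spec(V)\to S$ be a morphism carrying
$\Spec(K)$ into $S-\Delta$, and let $u\colon(Y-\Gamma)_K\to Y_K$ be the
inclusion. Then $u_!\one$ is admissible on $Y_V$.
\end{prop}

\begin{proof}
We may replace $S$ by a neighborhood of the image of the closed point of
$\Spec(V)$, and the assertion is Zariski local on $Y$. So we may assume that
the components of $\Delta$ have equations $t_1,\dots,t_r$, that those of
$\Gamma$ have equations $x_1,\dots,x_n$, and that $t_a=u_ax^{m_a}$ with $u_a$
a unit on $Y$ and $m_a\in\mathbb{N}^n$. Let
$Q\subseteq\G_{m,S}^r\times\A^n_S$ be the closed subscheme defined by
\[v_ay^{m_a}=t_a\qquad(1\le a\le r),\]
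where $v$ and $y$ are the coordinates on the two factors. Let $w$ denote the
coordinates on $\G_m^n$, and define
\[\phi\colon Y\times\G_m^n\to Q,\qquad y_l=w_lx_l,\quad v_a=u_aw^{-m_a}.\]

We claim that $\phi$ is smooth. This is an instance of Olsson's criterion
\cite{Ols}, and we check it directly. Give $Q$ the log structure with chart
$\mathbb{N}^n$ defined by the $y_l$. Then $t_a\mapsto v_ay^{m_a}$ makes $Q$ a
log scheme over $(S,\Delta)$, and $\phi$ is a strict morphism over
$(S,\Delta)$. Let $B_0\subseteq B$ be a square-zero thickening of affine
schemes, with compatible morphisms $B\to Q$ and $B_0\to Y\times\G_m^n$. Give
$B$ the log structure $\mathcal{M}_B$ pulled back from $Q$. By log
smoothness, $B_0\to Y$ extends to a morphism of log schemes $B\to Y$ over
$(S,\Delta)$. The images of $x_l$ and $y_l$ in $\mathcal{M}_B/\cO_B^\times$
agree, because they agree on $B_0$. Since $\mathcal{M}_B$ is integral, there
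is a unique unit $w_l$ on $B$ with $y_l=w_lx_l$ in $\mathcal{M}_B$, and it
lifts the given unit on $B_0$. The equality $u_ax^{m_a}=v_ay^{m_a}$ holds in
$\mathcal{M}_B$, so $v_a=u_aw^{-m_a}$. We have lifted $B\to Q$ along $\phi$,
which proves the claim.

Let $u'\colon Q^\circ\to Q_K$ be the open subset where $y_1\cdots y_n\neq0$.
The $t_a$ are nonzero in $K$. So $y$ identifies $Q^\circ$ with $\G_{m,K}^n$,
and the morphism $Q^\circ\to\A^{r+n}_K$, $y\mapsto((t_ay^{-m_a})_a,y)$, is
monomial. By Proposition \ref{p.mono}, restriction to
$\G_{m,V}^r\times\A^n_V$, and Remark \ref{r.local} (2), the motive $u'_!\one$
is admissible on $Q_V$. By (A2), $\phi^*u'_!\one$ is admissible on
$Y_V\times\G_m^n$. This motive is the pullback of $u_!\one$ along the
projection to $Y_V$, which is smooth and has a section. We conclude by the
second half of (A2).
\end{proof}

\subsection{The general case}

A \emph{$P$-alteration} is a proper, dominant and generically finite morphism
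of integral Noetherian schemes whose degree has all its prime factors in $P$.
We use the following case of \cite[Theorem 4.3.1]{Tem}, which refines
\cite[X Theorem 3.5]{ILO}.

\begin{theorem}[Temkin]\label{t.Tem}
Let $Y\to S$ be a dominant morphism of integral schemes of finite type over
$A$. There exist $P$-alterations $Y'\to Y$ and $S'\to S$ with regular
sources, a compatible morphism $Y'\to S'$, and strict normal crossing
divisors $\Gamma\subseteq Y'$ and $\Delta\subseteq S'$ such that
$(Y',\Gamma)\to(S',\Delta)$ is log smooth.
\end{theorem}

The hypothesis of loc.\ cit.\ that $S$ be universally $P$-resolvable holds by
part (i) of the same theorem, applied to $S$ over $A$ or over a prime field.

The next lemma replaces cohomological descent. The argument is that of Riou
\cite{Riou}.

\begin{lemma}\label{l.transfer}
Let $\pi\colon Z'\to Z$ be a $P$-alteration. Assume that $-1$ is a square in
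the function field $F$ of $Z$, or that $E$ is orientable. Then, over some
dense open subset of $Z$, the morphism $\pi$ is finite and $\one$ is a direct
summand of $\pi_*\one$.
\end{lemma}

\begin{proof}
By (F3) we may replace $\pi$ by its generic fiber $\Spec(F')\to\Spec(F)$.
Pullback along a purely inseparable extension is an equivalence on
$\SH[P^{-1}]$ \cite[Theorem 2.1.1]{EK}. So we may assume $F'/F$ separable, of
degree $d$ invertible in $\Z[P^{-1}]$. The composite
$\one\to\pi_*\one\simeq\pi_!\pi^!\one\to\one$ is given by the class of the
trace form in the Grothendieck--Witt ring $\mathrm{GW}(F)$
\cite[Theorem 1.9 and Section 5]{Hoy}. This class is $d$ plus a sum of
elements $\langle c\rangle-1$, with $c\in F^\times$. If $E$ is orientable,
these elements act by zero. If $-1$ is a square, the relation $\langle
c\rangle+\langle-c\rangle=1+\langle-1\rangle$ gives $2\langle c\rangle=2$,
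whence $(\langle c\rangle-1)^2=0$. In both cases the composite is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.adm}]
By (F2), it suffices to show that $h_!\one$ is admissible on $X$ for every
morphism of finite type $h\colon Z\to X_K$. We use induction on $n=\dim Z$,
the empty case being trivial. By localization and the induction hypothesis,
the assertion for a scheme of dimension $n$ is equivalent to the assertion
for any dense open subscheme, and it is insensitive to nilpotents. So we may
assume that $Z$ is integral and affine. Embedding $Z$ in $\A^N_K\times X_K$
and taking the closure, we may instead assume that $Z$ is an integral closed
subscheme of $\PP^N_{X_K}$.

Choose a finitely generated $A$-subalgebra $R\subseteq V$ containing a square
root of $-1$, with fraction field $K_0$, such that $X$ descends to an
$R$-scheme $X_0$ of finite type and $Z$ descends to a closed subscheme $Z_0$
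of $\PP^N_{X_0}\otimes_RK_0$. Let $S=\Spec(R)$ and let $Y$ be the closure of
$Z_0$ in $\PP^N_{X_0}$. Apply Theorem \ref{t.Tem} to $Y\to S$, and let $K_1$
be the function field of $S'$. Choose a $K_0$-embedding $K_1\to K$. By the
valuative criterion of properness it extends to an $S$-morphism $\Spec(V)\to
S'$.

The morphism $Y'\to Y\times_SS'$ is proper, so $Y'_V=Y'\times_{S'}\Spec(V)$
is proper over $X$. By Proposition \ref{p.log} and (A3), the assertion holds
for $(Y'-\Gamma)_K\to X_K$.

Since $Z_0$ is geometrically integral, $Z_0\otimes_{K_0}K_1$ is integral. The
morphism
\[\pi\colon Y'_{K_1}\to Z_0\otimes_{K_0}K_1\]
is a $P$-alteration, because its degree divides that of $Y'\to Y$. By Lemma
\ref{l.transfer}, there is a dense open subset $Z_1$ of its target over which
$\one$ is a direct summand of $\pi_*\one$. Shrinking $Z_1$, we may assume
that $Z'_1=\pi^{-1}(Z_1)$ does not meet $\Gamma$. Now $(Z'_1)_K$ is a dense
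open subscheme of $(Y'-\Gamma)_K$, which has dimension $n$. So the assertion
holds for $(Z'_1)_K$. By proper base change and passage to a direct summand,
it holds for $(Z_1)_K$. As the latter is dense and open in $Z$, it holds for
$Z$.
\end{proof}

\section{Nearby cycles over general bases}\label{s.3}

We now pass from valuation rings to alterations, by quasi-compactness, and
from alterations to blow-ups, by flattening.

\subsection{Alterations}

Let $S$ be an integral Noetherian scheme and let $K$ be an algebraic closure
of its function field. Let $\mathfrak{Z}$ be the Zariski--Riemann space of
valuation rings of $K$ having a center on $S$. It is quasi-compact. For
$V\in\mathfrak{Z}$, fix an affine open neighborhood $\Spec(R_0)\subseteq S$
of the center. An \emph{approximation} of $V$ is a pair $(R,R[1/r])$, where
$R\subseteq V$ is a finitely generated $R_0$-subalgebra and $r\in R$ is
nonzero. The approximations form a cofiltered system of pairs with limit
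$(V,K)$.

\begin{lemma}\label{l.cover}
Suppose that an approximation has been chosen for each $V\in\mathfrak{Z}$.
Then there exist an alteration $S'\to S$, a finite open cover $(S'_a)$ of
$S'$, and a nonempty open subset $U\subseteq\bigcap_aS'_a$, such that each
pair $(S'_a,U)$ maps over $S$ to one of the chosen approximations.
\end{lemma}

\begin{proof}
For an approximation $(R,R[1/r])$, the set of $V\in\mathfrak{Z}$ containing
$R$ is open. So there are finitely many chosen approximations
$(R_a,R_a[1/r_a])$ such that every $V\in\mathfrak{Z}$ contains some $R_a$. By
Nagata's theorem, $\Spec(R_a)$ is an open subscheme of a proper $S$-scheme
$S_a$. Let $S'$ be the schematic image of $\Spec(K)$ in the product of the
$S_a$ over $S$. It is an alteration of $S$. Let $S'_a$ be the inverse image
of $\Spec(R_a)$, and let $U$ be the intersection of the inverse images of the
$\Spec(R_a[1/r_a])$. Any point of $S'$ is the center of some
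$V\in\mathfrak{Z}$. If $V\supseteq R_a$, this point lies in $S'_a$ because
$S_a$ is separated. Hence the $S'_a$ cover $S'$.
\end{proof}

\begin{prop}\label{p.alt}
Let $X\to S$ be of finite type and let $M\in D_c(X)$. There exist an
alteration $S'\to S$ and a dense open subset $U\subseteq S'$ such that
$M|_{X_U}$ is admissible on $X_{S'}$ relative to $(S',U)$.
\end{prop}

\begin{proof}
By Theorem \ref{t.adm} and Lemma \ref{l.limit} (2), every $V\in\mathfrak{Z}$
has an approximation relative to which $M$ is admissible. Apply Lemma
\ref{l.cover} to these approximations. By Lemma \ref{l.limit} (1), $M$ is
admissible relative to each $(S'_a,U)$. We conclude by Remark \ref{r.local}
(3) and (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.alt}]
Combine Propositions \ref{p.alt} and \ref{p.formal}.
\end{proof}

\subsection{Blow-ups}

The following lemma plays the role of \cite[Lemmes 3.2 and 4.3]{Org}.

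\begin{lemma}\label{l.lift}
Let $Z'\to Z$ be an alteration of integral Noetherian schemes. There is a
nonzero coherent ideal $I\subseteq\cO_Z$ with the following property. If $R$
is a geometric local ring and $\Spec(R)\to Z$ is a morphism such that $IR$ is
nonzero and principal, then this morphism lifts to $Z'$.
\end{lemma}

\begin{proof}
By the flattening theorem \cite[Th\'eor\`eme 5.2.2]{RG}, there is a blow-up
$Z_1\to Z$ in a nonzero ideal $I$ such that the strict transform $Z'_1$ of
$Z'$ is flat over $Z_1$. Being also proper, dominant and generically finite,
$Z'_1\to Z_1$ is finite and surjective. Since $R$ is a domain, $IR$ is
invertible, so $\Spec(R)\to Z$ lifts to $Z_1$. The finite $R$-scheme
$Z'_1\times_{Z_1}\Spec(R)$ has a point over the algebraically closed fraction
field of $R$. This point is defined over $R$, because $R$ is integrally
closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.mod}]
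By Noetherian induction, Proposition \ref{p.alt} and Lemma \ref{l.limit} (1),
we can partition $S$ into finitely many integral locally closed subschemes
$O_\alpha$, with reduced closures $Z_\alpha$, and find alterations
$Z'_\alpha\to Z_\alpha$, with the following properties.
\begin{enumerate}[(a)]
\item $M$ is admissible relative to $(Z'_\alpha,U_\alpha)$, where $U_\alpha$
is the inverse image of $O_\alpha$.
\item The ideal $I_\alpha\subseteq\cO_{Z_\alpha}$ given by Lemma \ref{l.lift}
is the unit ideal on $O_\alpha$.
\end{enumerate}
Let $J_\alpha\subseteq\cO_S$ be the inverse image of $I_\alpha$ under
$\cO_S\to\cO_{Z_\alpha}$. Its zero locus is nowhere dense in $Z_\alpha$,
hence in $S$. Let $S'$ be the blow-up of $S$ in $\prod_\alpha J_\alpha$. Each
$J_\alpha\cO_{S'}$ is invertible.

Let $R$ be a geometric local ring over $S'$, with fraction field $K$. The
image of $\Spec(K)$ in $S$ lies in some $O_\alpha$. Since $R$ is a domain,
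$\Spec(R)\to S$ factors through $Z_\alpha$. The ideal $I_\alpha R=J_\alpha R$
is principal because $R$ is local, and it is nonzero by (b). By Lemma
\ref{l.lift}, we obtain a morphism of pairs $(R,K)\to(Z'_\alpha,U_\alpha)$
over $S$. By (a) and Lemma \ref{l.limit} (1), $M|_{X_K}$ is admissible
relative to $(R,K)$. It is good by Corollary \ref{c.good}.
\end{proof}

\section{Local acyclicity}\label{s.4}

This section proves Theorem \ref{t.ULA}. We first record a form of continuity
for modules.

\begin{lemma}\label{l.cont}
Let $T=\lim T_\alpha$ be a cofiltered limit with affine transition morphisms.
\begin{enumerate}
\item Let $j_\alpha\colon W_\alpha\to T_\alpha$ be a compatible system of
pairs with affine transition morphisms, with limit $j\colon W\to T$. Then
$j_*\one\simeq\colim(j_{\alpha*}\one)|_T$.
\item Let $\cA_\alpha$ be a compatible system of commutative algebras in the
$D(T_\alpha)$, and put $\cA=\colim\cA_\alpha|_T$. Let $C$ be a compact
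$\cA_\alpha$-module on a $T_\alpha$-scheme $X$. If
$C\boxtimes_{\cA_\alpha}\cA=0$ on $X_T$, then
$C\boxtimes_{\cA_\alpha}\cA_\beta=0$ on $X_{T_\beta}$ for some $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $L\in D_c(T_\alpha)$. By (F3), applying $\Hom(L|_T,-)$ to either side
gives $\colim_\beta\Hom(L|_{W_\beta},\one)$. The objects $L|_T$ generate
$D(T)$.

(2) Write $C_\beta$ and $C_\infty$ for the extensions of $C$ to $\cA_\beta$
and to $\cA$. For every compact $\cA_\alpha$-module $L$ on $X$, we have
\[
\Hom_{\cA}(L_\infty,C_\infty)=\colim_\beta\Hom_{\cA_\beta}(L_\beta,C_\beta).
\]
Indeed, this holds by (F3) if $L$ is the free module on a constructible
motive, and such modules generate the compact ones. Taking $L=C$, we find
that the identity of some $C_\beta$ is zero.
\end{proof}

Let $X\to S$ and $M\in D_c(X)$ be as in Theorem \ref{t.ULA}. For a morphism
$g\colon W\to T$ of $S$-schemes and $N\in D(W)$, write
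\[\theta_g(N)\colon M\boxtimes g_*N\to g_*(M\boxtimes N)\]
for the canonical map, and let $\Phi(T,W)$ be the cone of $\theta_g(\one)$.
It is a $g_*\one$-module on $X_T$. Suppose that $M$ is admissible relative to
$(T,W)$. By Proposition \ref{p.formal}, $\Phi(T,W)$ is then compact, and for
every pair $g'\colon W'\to T'$ over $(T,W)$ and every $N\in D(W')$ we have
\begin{equation}\label{e.Phi}
\mathrm{Cone}(\theta_{g'}(N))\simeq\Phi(T,W)\boxtimes_{g_*\one}g'_*N.
\end{equation}

\begin{lemma}\label{l.Phi}
Assume condition (2) of Theorem \ref{t.ULA}. Let $Z\subseteq S$ be an
integral closed subscheme. There exist an alteration $Z'\to Z$ and a dense
open subset $U\subseteq Z'$ such that $\theta_g$ is an isomorphism for every
pair $g$ over $(Z',U)$.
\end{lemma}

\begin{proof}
Let $V$ be a valuation ring over $S$ with algebraically closed fraction field
$K$. We first show that $\Phi(V,K)=0$. This module is compact by Theorem
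\ref{t.adm}. Let $\fp$ be a prime ideal of $V$. By Lemma \ref{l.cont} (1),
the algebra $j_*\one_K$ is compatible with localization at $\fp$. So, by
\eqref{e.Phi}, the restriction of $\Phi(V,K)$ to $X_{V_\fp}$ is
$\Phi(V_\fp,K)$. Condition (2) for $V_\fp$ then shows that $\Phi(V,K)$
vanishes on the fiber at $\fp$. The residue field at $\fp$ is the filtered
colimit of the rings $(V/a)[1/b]$, with $a\in\fp$ and $b\notin\fp$. By Lemma
\ref{l.cont} (2), $\Phi(V,K)$ vanishes over one of these rings. The
constructible topology of $\Spec(V)$ is quasi-compact, so finitely many of
the resulting constructible subsets cover $\Spec(V)$. Localization now gives
$\Phi(V,K)=0$.

Now let $V$ run through the Zariski--Riemann space attached to $Z$ in Section
\ref{s.3}. By Theorem \ref{t.adm} and Lemma \ref{l.limit} (2), $V$ has an
approximation relative to which $M$ is admissible. By \eqref{e.Phi} and Lemma
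\ref{l.cont}, we may refine it so that its module $\Phi$ is zero. Lemma
\ref{l.cover} provides $Z'$, an open cover $(Z'_a)$, and $U$. By
\eqref{e.Phi}, $\theta_g$ is an isomorphism for every pair $g\colon W\to T$
over some $(Z'_a,U)$. As this assertion is Zariski local on $T$, it holds for
every pair over $(Z',U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ULA}]
To deduce (2) from (1), take $g\colon\Spec(K)\to\Spec(V)$ and $N=\one$, and
restrict to the closed fiber.

Assume (2). Call $g$ \emph{acyclic} if $\theta_g(N)$ is an isomorphism for
all $N$. Proper morphisms of finite presentation are acyclic by (F1). For
composable $g$ and $g'$, we have
\[\theta_{gg'}(N)=g_*\theta_{g'}(N)\circ\theta_g(g'_*N).\]
So acyclic morphisms are stable under composition. Moreover:
\begin{itemize}
\item[$(*)$] if $g'$ and $gg'$ are acyclic, then $\theta_g$ is an isomorphism
on the thick subcategory generated by the image of $g'_*$.
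\end{itemize}

By Noetherian induction and Lemma \ref{l.Phi}, there is a stratification of
$S$ by integral subschemes $O_1,\dots,O_r$, each $O_\alpha$ open in the
complement of the preceding ones, with the following property. There is an
alteration $Z'_\alpha$ of the reduced closure of $O_\alpha$ such that every
pair over $(Z'_\alpha,U_\alpha)$ is acyclic, where $U_\alpha$ is the inverse
image of $O_\alpha$. Since $P$ contains all primes and $E$ is orientable,
Lemma \ref{l.transfer} allows us to assume in addition that $\pi\colon
U_\alpha\to O_\alpha$ is finite and that $\one$ is a direct summand of
$\pi_*\one$.

Let $g\colon W\to T$ be a morphism of $S$-schemes. Suppose first that $W\to
S$ factors through some $O_\alpha$. Put $W'=W\times_{O_\alpha}U_\alpha$ and
$T'=T\times_SZ'_\alpha$. The morphism $W'\to T'$ is acyclic by the choice of
$Z'_\alpha$. The morphisms $T'\to T$ and $\pi\colon W'\to W$ are proper of
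finite presentation, hence acyclic. So $g\pi$ is acyclic. Every $N\in D(W)$
is a direct summand of $\pi_*\pi^*N\simeq\pi_*\one\otimes N$. By $(*)$, $g$
is acyclic.

In general, let $\iota_\alpha\colon W\times_SO_\alpha\to W$ be the
inclusions. By the preceding case, $\iota_\alpha$ and $g\iota_\alpha$ are
acyclic. By localization, every object of $D(W)$ is a finite iterated
extension of objects in the images of the $\iota_{\alpha*}$. We conclude by
$(*)$.
\end{proof}

\begin{remark}\label{r.Gabber}
For \'etale sheaves, Gabber proved that it suffices to test local acyclicity
on curves finite over strict localizations of $S$ \cite[Theorem 6.5]{LZ}. His
argument uses the fact that a constructible sheaf on a Noetherian scheme
vanishes if it vanishes at all locally closed points. We do not know this for
constructible motives, even on a curve over $\overline{\mathbb{F}}_p$. This
is why Theorem \ref{t.ULA} allows valuation rings whose residue fields are
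transcendental over those of $S$.
\end{remark}

\end{document}
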